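\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}
\title[Dominoes and sine-Gordon vertex operators]{Two-periodic dominoes and the vertex operators of the sine-Gordon field at the free fermion point}
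\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the joint law of the heights of finitely many individual faces in the near-critical two-periodic domino tiling of the plane. For any number of points and all complex charges, neutral or not, we expand the electric correlators with explicit constants and an error that is smaller than the leading order by a factor $\eps^2$, where $\eps$ is the mesh size. The coefficients are values of a single entire function of the charges. We identify this function with the vertex operator correlation of the massless sine-Gordon field at $\beta=4\pi$. We also prove that the height field and its exponentials converge jointly in law to the sine-Gordon field and its imaginary multiplicative chaos.
\end{abstract}
\maketitle

\section{Introduction}
In the rough phase of a dimer model, the height function paired with a test function converges to the Gaussian free field \cite{K,KOS}. The heights of individual faces carry finer information. Their joint characteristic function, the \emph{electric correlator}, vanishes like a power of the mesh size, so its asymptotics cannot be read off from a limit theorem for the smeared field. Electric correlators at criticality were studied by Pinson \cite{Pi} and Dub\'edat \cite{D}. Here we compute them at the transition between the rough and smooth phases.

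Chhita \cite{Ch} showed that height fluctuations at this transition are not Gaussian. For two-periodic weights, Mason \cite{M} proved that the two-point function of the smeared height converges to that of the sine-Gordon field $SG(4\pi,z)$ of \cite{BW}, for certain test functions with zero mean and disjoint supports. Berestycki, Mason and Rey \cite{BMR}, answering a conjecture of \cite{BH}, obtained all moments of the smeared height in bounded Temperleyan domains. In the continuum, Bauerschmidt, Mason and Webb \cite{BMW} constructed the vertex operators of $SG(4\pi,z)$ and identified their neutral correlations with Sato--Miwa--Jimbo tau functions. We are not aware of an earlier derivation of these correlations from dimer heights for general charges.

We use the model of \cite{M}. The \emph{$a$-face} $x\in\Z^2$ is the face of the square grid with centre $2x+(\frac12,\frac12)$. Edges of $a$-faces have weight $a$, and all other edges have weight $1$. With $\gamma$ the Euler--Mascheroni constant, fix $z\in\R\setminus\{0\}$ and put
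\[
\mu=4\pi e^{-\gamma/2}|z|,\qquad a=1-\sqrt2\,\mu\eps .
\]
Define $p\in(0,1)$ and $m$ by
\begin{equation}\label{pdef}
a=\prod_{j=1,3,5,\dots}\Big(\frac{1-p^j}{1+p^j}\Big)^2,\qquad m=4\sqrt2\,p .
\end{equation}
Then $p=\mu\eps/\sqrt8+O(\eps^2)$ and $m=2\mu\eps+O(\eps^2)$. Let $h$ be the height function and let $H$ be $h$ minus its spatial average, which is the stationary version of $h$ (Section \ref{sec:det}). On $a$-faces $H$ is integer valued, so the charges $\alpha_j$ below matter only modulo $\Z$.

For the sine-Gordon field $\varphi$, fix a smooth compactly supported probability density $\eta$, write $\eta_\delta=\delta^{-2}\eta(\cdot/\delta)$, and set
\[
V^\alpha_\delta(y)=\frac{e^{i\sqrt{4\pi}\alpha(\eta_\delta*\varphi)(y)}}{\E_{SG}\big[e^{i\sqrt{4\pi}\alpha(\eta_\delta*\varphi)(0)}\big]} .
\]

\begin{theorem}\label{main}
Let $n\ge1$. The Fredholm determinant $\tau(y;\alpha)$ of Definition \ref{taudef} is continuous in the distinct points $y_1,\dots,y_n\in\R^2$, is entire in $\alpha\in\C^n$, and has the following properties.

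\textup{(i)} Let $\mathcal X$ be a compact set of $n$-tuples of distinct points, and let $M>0$. As $\eps\to0$,
\begin{equation}\label{expansion}
\E_a\Big[\prod_{j=1}^ne^{2\pi i\alpha_jH(x_j)}\Big]=\frac1{(1+2p)^n}\sum_{k\in\{-1,0,1\}^n}p^{\sum_j(\alpha_j+k_j)^2}\,\tau(mx;\alpha+k)+O\big(p^{2+\re\sum_j\alpha_j^2}\big),
\end{equation}
uniformly over $a$-faces with $mx\in\mathcal X$ and over $|\re\alpha_j|\le\frac12$, $|\im\alpha_j|\le M$.

\textup{(ii)} For $\alpha\in(-\frac12,\frac12)^n$ and distinct $y_1,\dots,y_n$,
\[
\tau(\mu y;\alpha)=\lim_{\delta\to0}\E_{SG}\Big[\prod_{j=1}^nV_\delta^{\alpha_j}(y_j)\Big].
\]
\end{theorem}

In particular, if $2\eps x_j\to y_j$ and all $|\re\alpha_j|<\frac12$, then
\[
(\mu\eps/\sqrt8)^{-\sum_j\alpha_j^2}\,\E_a\Big[\prod_je^{2\pi i\alpha_jH(x_j)}\Big]\to\tau(\mu y;\alpha).
\]
When some $\re\alpha_j=\pm\frac12$, several terms of \eqref{expansion} have the same order. Since \eqref{expansion} is uniform over a full period, Fourier inversion gives the joint law itself: uniformly in $l\in\Z^n$,
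\[
\P_a\big(H(x_j)=l_j\text{ for all }j\big)=\frac1{(1+2p)^n}\int_{[-3/2,3/2]^n}p^{|\alpha|^2}\tau(mx;\alpha)e^{-2\pi i\alpha\cdot l}\,d\alpha+O(\eps^2).
\]

Our second result concerns the fields. For $f\in C_c^\infty(\R^2)$ put
\[
H_\eps(f)=\eps^2\sum_{\mathsf f}H(\mathsf f)f(\eps c_{\mathsf f}),\qquad W^\alpha_\eps(f)=4\eps^2p^{-\alpha^2}\sum_{x\in\Z^2}e^{2\pi i\alpha H(x)}f(2\eps x),
\]
where the first sum is over all faces $\mathsf f$, with centres $c_{\mathsf f}$.

\begin{theorem}\label{fields}
For $\alpha\in(-\frac12,\frac12)$ and $f\in C_c^\infty(\R^2)$, the limit $V^\alpha(f)=\lim_{\delta\to0}\int fV^\alpha_\delta$ exists in $L^2$. As $\eps\to0$,
\[
\big(\sqrt\pi H_\eps(f),W_\eps^\alpha(f)\big)_{f,\alpha}\to\big(\varphi(f),V^\alpha(f)\big)_{f,\alpha}
\]
in finite-dimensional distributions. Moreover, for all $N$ and all $f_1,\dots,f_N\in C_c^\infty(\R^2)$,
\begin{equation}\label{moments}
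\E_a\Big[\prod_{j=1}^NH_\eps(f_j)\Big]\to\pi^{-N/2}\,\E_{SG}\Big[\prod_{j=1}^N\varphi(f_j)\Big].
\end{equation}
If the $f_j$ have mean zero, then \eqref{moments} also holds with $h$ in place of $H$.
\end{theorem}

Section \ref{sec:dimer} describes the dimer model by a transfer operator and states its diagonalisation. Section \ref{sec:sg} collects the facts we need about the sine-Gordon field and defines $\tau$. Section \ref{sec:height} expresses height correlations as determinants and ends with the proofs of Theorem \ref{main}(ii) and Theorem \ref{fields}. Section \ref{sec:asymp} proves the diagonalisation and Theorem \ref{main}(i); from Section \ref{sec:height} it uses only Section \ref{sec:det}.

\begin{remark}
The main theorem of \cite{M} is the case $N=2$ of \eqref{moments}, for test functions that are sums of derivatives of disjointly supported functions. The constant is printed there as $1/(4\pi)$. With the height convention of \cite{M}, which we keep, it should be $1/\pi$; this is also the ratio of the dimer and sine-Gordon gradient correlations computed in that paper. The limit \eqref{moments} is a whole-plane counterpart of \cite{BMR} and serves here as a step towards the results on exponentials. The field $V^\alpha$ is the imaginary chaos of \cite{BMW}, normalised to have mean one.
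\end{remark}

\begin{remark}
The closest work in method is Palmer's. In \cite{P1} he defined lattice monodromy fields as operators and controlled their massive scaling limit, and in \cite{P2} he computed tau functions in a transfer formalism. The determinants of Section \ref{sec:height} are of this kind. The elliptic parametrisation is close to that of \cite{BCT}. The one-point law in Proposition \ref{loops}(a) is equivalent to the known equidistant entanglement spectrum of the dimerised hopping chain; see \cite{EDTP}. The sum over shifted charges in \eqref{expansion} has the form proposed by Basor and Tracy \cite{BT} for Toeplitz determinants.
\end{remark}

\begin{remark}
Theorem \ref{main} concerns $a$-faces at distances comparable to the correlation length. We do not claim that \eqref{expansion} remains uniform when points merge.
\end{remark}

\section{The dimer model}\label{sec:dimer}
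A vertex of $\Z^2$ is black if its coordinates have even sum. Let $D$ be the symmetric nearest-neighbour operator on $\ell^2(\Z)$ with $D(2s,2s+1)=a$ and $D(2s+1,2s+2)=1$. Then $K=D\otimes1+i\,1\otimes D$ is a Kasteleyn operator for our weights, and
\begin{equation}\label{KK}
K^*K=D^2\otimes1+1\otimes D^2\ge2(1-a)^2 .
\end{equation}
The measure $\P_a$ of \cite{KOS,M} is the determinantal process on edges $e=(\mathsf b,\mathsf w)$ with kernel $K(\mathsf b,\mathsf w)K^{-1}(\mathsf w,\mathsf b')$.

Consider the vertical edge from $(j,2t)$ to $(j,2t+1)$. We put a \emph{particle} at site $j$ of row $t$ if $j$ is even and this edge is a dimer, or if $j$ is odd and it is not. The sites $2s+1,2s+2$ form \emph{cell} $s$. We identify $\cH=\ell^2(\Z)$ with $L^2(\{|u|=1\};\C^2)$ by $\psi\mapsto\sum_su^s(\psi(2s+2),\psi(2s+1))^{\mathsf T}$, so that $u$ is the shift by one cell. Let $\chi$ be the projection onto the cells $s\ge0$, and let
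\begin{equation}\label{Tdef}
T(u)=\begin{pmatrix}a&1-a/u\\1-au&a+2/a-u-1/u\end{pmatrix}.
\end{equation}
This matrix is Hermitian, with determinant $1$ and trace $2(a+1/a)-u-1/u>2$. Hence $T=r^{-1}P+rQ$, where $0<r(u)<1$ and $P(u)$, $Q(u)=1-P(u)$ are orthogonal projections of rank one, analytic in $u$. Both $T$ and $T^{-1}$ couple only equal or adjacent cells.

\begin{lemma}\label{particles}
The particles form a determinantal process whose kernel between rows $t$ and $t'$ is $T^{-t}(P-\ind_{t<t'})T^{t'}$.
\end{lemma}
\begin{proof}
For now, define an operator $0<r<1$ on $\cH$ by $a(r+r^{-1})=D^2+1+a^2$, and put $\cG_l=(-r)^{|l|}/(r^{-1}-r)$. The block of $(K^*K)^{-1}$ between horizontal lines at distance $2l$ is $\cG_l/a$, and blocks at odd distance vanish. Write $l=t-t'$ and split $\cH$ into even and odd sites, with projections $\Pi_0,\Pi_1$. Since $K^{-1}=K^*(K^*K)^{-1}$, the kernel of our vertical edges is
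\[
\begin{pmatrix}a\cG_l+\cG_{l+1}&iD\cG_l\\ iD\cG_l&a\cG_l+\cG_{l-1}\end{pmatrix}.
\]
Exchanging particles and holes on the odd sites negates the second row and adds $\ind_{l=0}\Pi_1$ \cite[Appendix A.3]{BOO}. The result is $\cG_l(\tilde T-r)$ for $l\ge0$ and $\cG_l(\tilde T-r^{-1})$ for $l<0$, where
\[
\tilde T=a\Pi_0+\tilde D+(r+r^{-1}-a)\Pi_1,\qquad\tilde D=i(\Pi_0-\Pi_1)D .
\]
Here $\tilde D$ is self-adjoint and $\tilde D^2=D^2$. Conjugation by a diagonal unitary makes its entries $-a$ and $1$, and turns $\tilde T$ into \eqref{Tdef}. A further conjugation removes the sign $(-1)^l$. This leaves $r^lP$ for $l\ge0$ and $-r^{-l}Q$ for $l<0$.
\end{proof}

Put $L=\log(1/p)$, $q=e^{-\pi^2/L}$, and
\begin{equation}\label{Fdef}
F(\theta)=\prod_{j=1,3,\dots}\frac{(1-p^je^\theta)(1-p^je^{-\theta})}{(1+p^je^\theta)(1+p^je^{-\theta})},\quad F_\pm=F(\theta\pm\tfrac{i\pi}4),\quad u(\theta)=\frac{F_-}{F_+},\quad w(\theta)=F_+F_- .
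\end{equation}
Let $\Gamma_0=[-L,L]$ and $\Gamma_1=\Gamma_0+i\pi$.

\begin{theorem}\label{diag}
There is a unitary map from $\cH$ to $L^2(\Gamma_0\cup\Gamma_1)$ under which $Q$ and $P$ become the restrictions to $\Gamma_0$ and $\Gamma_1$, the shift and $T$ become multiplication by $u(\theta)$ and $w(\theta)$, and $\chi$ becomes the orthogonal projection onto the closed span of the functions $e_\nu(\theta)=e^{i\pi\nu\theta/L}$, $\nu\in\Z+\frac12$.
\end{theorem}

The proof is in Section \ref{sec:exact}. In the coordinate $\xi=\re\theta$ we have $\cH=L^2([-L,L];\C^2)$. The operator $r$ is multiplication by $w(\xi)$, and the shift is $u(\xi)Q+u(\xi)^{-1}P$. For $k\in\frac\pi L(\Z+\frac12)$, the projection $\chi$ acts on $e^{ik\xi}\C^2$ by the matrix
\begin{equation}\label{chihat}
\hat\chi(k)=\frac1{2\cosh\pi k}\begin{pmatrix}e^{\pi k}&1\\1&e^{-\pi k}\end{pmatrix}.
\end{equation}

\section{The sine-Gordon field}\label{sec:sg}
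The field $SG(4\pi,z)$ is the random tempered distribution constructed in \cite[Theorem 1.3]{BW}. Formally it is the Gaussian free field reweighted by $\exp(2z\int{:}\cos\sqrt{4\pi}\varphi{:})$. Its law is Euclidean invariant and does not depend on the sign of $z$ \cite[Section 1.4]{BMW}.

Write $\partial_0,\partial_1$ for the horizontal and vertical derivatives. Let $\gamma^0,\gamma^1$ be anticommuting Hermitian involutions of $\C^2$; any two such pairs are unitarily equivalent. Let $S$ be the decaying fundamental solution of $\gamma^0\partial_0+\gamma^1\partial_1+\mu$. A sum over \emph{cycles} runs over the $(N-1)!$ cyclic orders $(j_1,\dots,j_N)$ of $\{1,\dots,N\}$, with $j_{N+1}=j_1$.

\begin{theorem}[{\cite[Theorems 1.1, 1.3 and 1.6]{BW}}]\label{BWthm}
Let all test functions be in $C_c^\infty(\R^2)$.

\textup{(a)} The field is centred, and its covariance has Fourier transform $\mu^{-2}\mathsf C(|k|/\mu)$, where
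\[
\mathsf C(k)=\frac1{k^2}-\frac{4\operatorname{arsinh}(k/2)}{k^3\sqrt{4+k^2}} .
\]

\textup{(b)} For $N\ge3$, the joint cumulant of $\varphi(\partial_0f_1),\dots,\varphi(\partial_0f_N)$ is $\pi^{N/2}\int\mathcal F_N(y)\prod_jf_j(y_j)\,dy$, with the locally integrable kernel
\[
\mathcal F_N(y)=(-1)^{N-1}\sum_{\rm cycles}\tr\prod_{i=1}^N\big(S(y_{j_i}-y_{j_{i+1}})\gamma^1\big).
\]

\textup{(c)} If $\int f=0$, then $\E_{SG}[e^{i\varphi(f)}]\ge\exp(-\frac12(f,(-\Delta)^{-1}f))$.
\end{theorem}

Part (b) is obtained by adding the formulae of \cite{BW} for $-i\partial\varphi$ and $i\bar\partial\varphi$, whose sum is $-\partial_0\varphi$. They are stated there for limits of cumulants of regularised fields. These limits are the cumulants of $\varphi$, because all moments converge.

\begin{definition}\label{taudef}
Label distinct points $y_1,\dots,y_n$ from bottom to top, breaking ties from left to right. For $j<k$ write $y_k-y_j=(\Delta_0,\Delta_1)$, and put
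\[
g^\infty_{jk}(\xi)=g^\infty_{kj}(\xi)=e^{i\Delta_0\sinh\xi-\Delta_1\cosh\xi},\qquad
\mathsf s_\alpha(v)=\frac{i(e^{2\pi i\alpha}-1)e^{-\alpha v}}{4\pi\sinh(v/2)} .
\]
For each ordered pair $j\ne k$ take a separate copy $\ell_{jk}$ of the line $\R+i\vartheta/(j+k)$, where $\vartheta>0$ is small. On the disjoint union of these lines define
\begin{equation}\label{kernel}
\mathsf K(\xi,\xi')=\operatorname{sgn}(j-k)\,g^\infty_{jk}(\xi)\,\mathsf s_{\alpha_k}\big(\xi-\xi'+i\pi\ind_{j>k}+i\pi\ind_{k>l}\big),\qquad\xi\in\ell_{jk},\ \xi'\in\ell_{kl},
\end{equation}
and $\mathsf K=0$ on $\ell_{jk}\times\ell_{k'l}$ for $k'\neq k$. Then $\tau(y;\alpha)=\det(1+\mathsf K)$, defined by its Fredholm series. For $n=1$ we set $\tau=1$.
\end{definition}

The argument of $\mathsf s_{\alpha_k}$ in \eqref{kernel} has imaginary part in $(0,2\pi)$, so the kernel is smooth. For small $\vartheta$ we have $|g^\infty_{jk}(\xi)|\le e^{-c\cosh\re\xi}$ on $\ell_{jk}$. By Hadamard's inequality the series converges and is entire in $\alpha$, and by Cauchy's theorem it does not depend on $\vartheta$.

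\section{The height field}\label{sec:height}
\subsection{Determinant formulae}\label{sec:det}
Crossing an edge $e$ with its white vertex on the right changes $h$ by $\ind_{e\text{ is a dimer}}-\frac14$, and $h$ vanishes at the $a$-face $0$. If $\cN(s,t)$ is the number of particles in cell $s$ of row $t$, then
\begin{equation}\label{grad}
h(s,t)-h(s+1,t)=\cN(s,t)-1 .
\end{equation}
These increments are centred because $\tr P(u)=1$. Vertical increments between $a$-faces are centred too, by reflection in the diagonal.

Let $\omega_R$ be multiplication by $(1-s/R)\ind_{0\le s\le R}$ on cell $s$. By \eqref{grad},
\[
H^R(s,t)=h(s,t)-\frac1R\sum_{s'=1}^Rh(s+s',t)
\]
is the centred linear statistic of $u^s\omega_Ru^{-s}$ in row $t$. The statistic of a real function $\omega$ has variance $\|Q\omega P\|_2^2$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The entries of $P$ decay exponentially, so $\|[P,\chi]\|_2<\infty$ and $\|[P,\chi-\omega_R]\|_2^2=O(1/R)$. Hence $H^R(x)$ converges in $L^2$ to a stationary centred field $H(x)$. The increments of $h$ are centred and have exponentially decaying covariances, so $h(x)-H(x)$ does not depend on $x$. This is the spatial average of $h$, and subtracting it defines $H$ on all faces.

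We write $X_{PP},X_{PQ},\dots$ for the blocks of an operator $X$. If each $U_j$ has $\|[P,U_j]\|_2<\infty$ and invertible $PP$-block, set
\[
\cR(U_1,\dots,U_n)=\det\big((U_1\cdots U_n)_{PP}(U_n)_{PP}^{-1}\cdots(U_1)_{PP}^{-1}\big),\qquad\cT(U)=(Q+UP)^{-1}(U-1).
\]
The determinant exists since $(XY)_{PP}-X_{PP}Y_{PP}=X_{PQ}Y_{QP}$ is trace class. On $\cH^n$ define $J_{jk}=\ind_{j<k}$, $\cK_{jk}=P-J_{jk}$ and $G_{jk}=P\ind_{j>k}-Q\ind_{j<k}$. Let $U$ and $\cT$ be block diagonal with entries $U_j$ and $\cT(U_j)$. If every $U_j-1$ has finite rank, then
\begin{equation}\label{algebra}
\det(1+(U-1)\cK)=\det(U_1\cdots U_n)_{PP},\qquad\cR(U_1,\dots,U_n)=\det(1+\cT G).
\end{equation}
For the first identity, which needs no invertibility, factor out the unipotent operator $1-(U-1)J$ and note that the blocks of $(1-(U-1)J)^{-1}(U-1)$ sum to $U_1\cdots U_n-1$. The second then follows from $1+(U-1)\cK=(Q+UP)(1+\cT G)$.

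For $x=(s,t)$ put $g_x=u^sT^t$. If $t_1\le\dots\le t_n$ and $U_j^R=g_{x_j}e^{2\pi i\alpha_j\omega_R}g_{x_j}^{-1}$, then Lemma \ref{particles} and \eqref{algebra} give
\begin{equation}\label{finiteR}
\E_a\big[e^{2\pi i\sum_j\alpha_jH^R(x_j)}\big]=e^{-2\pi i\tr(P\omega_R)\sum_j\alpha_j}\det(U^R_1\cdots U^R_n)_{PP}.
\end{equation}
Points in the same row are handled by merging their factors.

Say that $X_R\to X$ \emph{regularly} if $X_R\to X$ and $X_R^*\to X^*$ strongly and $\|[P,X_R-X]\|_2\to0$. Then $\omega_R\to\chi$ regularly. Regular convergence is preserved by products, and by power series that converge uniformly in the algebra norm $\|X\|+\|[P,X]\|_2$. It implies trace norm convergence of products $X_{PQ}Y_{QP}$. The trace of a cyclic word containing both a factor $P$ and a factor $Q$ will always mean the trace of such a product.

Call a list $x_1,\dots,x_n$ \emph{admissible} if for all $j<k$ either $t_j\le t_k$ or $|s_j-s_k|>|t_j-t_k|$. Repeated points are allowed. Put
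\[
\hat G_{jk}=g_{x_j}^{-1}G_{jk}g_{x_k}=g_{jk}(\xi)G_{jk},\qquad g_{jk}=g_{kj}=u(\xi)^{s_k-s_j}w(\xi)^{t_k-t_j}\quad(j<k).
\]
Also put $\cT_\alpha=\cT(e^{2\pi i\alpha\chi})$, $Z(\alpha)=\sum_{k\in\Z}p^{(\alpha+k)^2}$ and
\[
\cR_a(x;\alpha)=\frac{\E_a\big[\prod_je^{2\pi i\alpha_jH(x_j)}\big]}{\prod_j\E_a\big[e^{2\pi i\alpha_jH(x_j)}\big]} .
\]

\begin{proposition}\label{loops}
\textup{(a)} $H(x)$ is integer valued, with $\P_a(H(x)=k)$ proportional to $q^{k^2}$. For all $\alpha\in\C$ we have $\E_a[e^{2\pi i\alpha H(x)}]=Z(\alpha)/Z(0)$.

\textup{(b)} For an admissible list and $\alpha$ near $0$,
\begin{equation}\label{loopsum}
\log\cR_a(x;\alpha)=\sum_{N\ge2}\frac{(-1)^{N-1}}N\sum_{j_1,\dots,j_N}\tr\big(\hat G_{j_1j_2}\cT_{\alpha_{j_2}}\hat G_{j_2j_3}\cT_{\alpha_{j_3}}\cdots\hat G_{j_Nj_1}\cT_{\alpha_{j_1}}\big).
\end{equation}
\end{proposition}
\begin{proof}
(a) Let $\alpha$ be real and $\lambda=e^{2\pi i\alpha}$. For $n=1$, the right side of \eqref{finiteR} equals $\det((e^{2\pi i\alpha\omega_R})_{PP}\,e^{-2\pi i\alpha(\omega_R)_{PP}})$. It converges to the same expression with $\chi$ in place of $\omega_R$. By Theorem \ref{diag}, $\chi_{PP}$ has eigenvalues $q^{2\nu}/(1+q^{2\nu})$, $\nu\in\Z+\frac12$. Pairing $\nu$ with $-\nu$ and using Jacobi's triple product,
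\[
\E_a[e^{2\pi i\alpha H(x)}]=\prod_{\nu>0}\frac{(1+\lambda q^{2\nu})(1+\lambda^{-1}q^{2\nu})}{(1+q^{2\nu})^2}=\frac{\sum_kq^{k^2}\lambda^k}{\sum_kq^{k^2}} .
\]
Poisson summation gives $Z(\alpha)/Z(0)$. By H\"older's inequality, all electric correlators are therefore entire.

(b) Suppose first that $t_1\le\dots\le t_n$. By \eqref{finiteR} and \eqref{algebra}, the ratio for $H^R$ is $\cR(U_1^R,\dots,U_n^R)=\det(1+\cT G)$. Expand its logarithm. Each nonzero word contains both $P$ and $Q$, and a word of length $N$ is $O((C|\alpha|)^N)$ uniformly in $R$. Letting $R\to\infty$ gives \eqref{loopsum}. It also shows that $\cR_a(x;\alpha)=\cR(U_1,\dots,U_n)$ with $U_j=g_{x_j}e^{2\pi i\alpha_j\chi}g_{x_j}^{-1}$.

For an arbitrary order of the points, the same limit shows that the right side of \eqref{loopsum} is $\log\cR(U_1,\dots,U_n)$. An admissible list can be sorted by exchanging adjacent points $x,x'$ with $|s-s'|>|t-t'|$, so it remains to show that this leaves $\cR$ unchanged. Say $s'>s$. The matrix of $g_{x'-x}\chi g_{x'-x}^{-1}$ is supported on cells $\ge0$ in both indices, so it commutes with $\chi$. Thus the product $U_1\cdots U_n$ is unchanged. Next, $g_x\chi g_x^{-1}-\chi$ has finite rank. Hence $(U_j)_{PP}=B_jC_j$, where $B_j-1$ has finite rank and the operators $C_j=(e^{2\pi i\alpha_j\chi})_{PP}$ commute. Therefore
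\[
\cR(U_1,\dots,U_n)=\det\Big((U_1\cdots U_n)_{PP}\prod_jC_j^{-1}\Big)\Big/\prod_j\det B_j
\]
is unchanged as well.
\end{proof}

\subsection{Cumulants and the smeared field}
From now on $a$ is close to $1$, and constants do not depend on $a$. For a $2L$-periodic function $\phi(\xi)$ and $\Pi\in\{P,Q\}$,
\begin{equation}\label{comm}
\|[\phi,\chi]\|_2\le C\|\phi'\|_{L^2},\qquad\|[\phi\Pi,\chi]\|_2\le C\|\phi\|_{H^1}.
\end{equation}
Indeed, with $\hat\phi(l)=\int_{-L}^L\phi e^{-il\xi}d\xi$ and $\Pi\in\{1,P,Q\}$,
\begin{equation}\label{riemann}
\|[\phi\Pi,\chi]\|_2^2=\frac1{(2L)^2}\sum_{k,k'}|\hat\phi(k-k')|^2\,\|\Pi\hat\chi(k')-\hat\chi(k)\Pi\|_2^2 .
\end{equation}
Both $\hat\chi'$ and $[P,\hat\chi]$ decay exponentially. So $L^{-1}\sum_k\|\hat\chi(k+l)-\hat\chi(k)\|_2^2\le Cl^2$ and $L^{-1}\sum_k\|[P,\hat\chi(k)]\|_2^2\le C$, and \eqref{comm} follows from Parseval's identity. Taking $\phi=w^d$ with $d\ge0$ and using Lemma \ref{uw} of the appendix,
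\begin{equation}\label{Lambda}
\|[r^d\Pi,\chi]\|_2^2\le C\int_{-L}^Le^{-cmd\cosh\xi}d\xi\le C\Lambda(d),\qquad\Lambda(d)=1+\log_+\frac1{m(1+d)} .
\end{equation}

\begin{lemma}\label{cumulants}
For $N\ge2$ let $\kappa_a(x)$ be the joint cumulant of $H(x_1),\dots,H(x_N)$. Then
\[
|\kappa_a(x)|\le CN\cdot N!\,\Lambda\big(\max_{j,k}|t_j-t_k|/N\big).
\]
Suppose that $a\to1$ and $mx_j\to y_j$, where the $y_j$ need not be distinct but do not all lie on one horizontal line. Then $\kappa_a(x)$ has a limit $\kappa_N(y)$ depending only on $y$.
\end{lemma}
\begin{proof}
Order the points so that $t_1\le\dots\le t_N$. Since $\cT_\alpha=2\pi i\alpha\chi+O(\alpha^2)$, \eqref{loopsum} gives
\begin{equation}\label{kappa}
\kappa_a(x)=(-1)^{N-1}\sum_{\rm cycles}\tr(\hat G_{j_1j_2}\chi\cdots\hat G_{j_Nj_1}\chi).
\end{equation}
Each cycle has an ascending step and a descending step that span at least $d=(t_N-t_1)/N$ rows each. Its trace therefore has the form $\tr(r^dQXP\cdot r^dPYQ)$, where $X,Y$ are products of factors $\chi$ and of contractions that commute with $r$ and $P$. Now $r^dQXP=[r^dQ,X]P$, and likewise for $Y$. The Leibniz rule and \eqref{Lambda} give the bound.

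For the limit, pass to a subsequence with a fixed order and extend all operators by zero to $L^2(\R;\C^2)$. By Lemma \ref{uw}, the contractions and their adjoints converge strongly. Also $\chi$ converges strongly to the Fourier multiplier $\chi^\infty$ with symbol \eqref{chihat}. Indeed, for $\psi\in C_c^\infty$ and large $L$, Poisson summation gives $\chi\psi=\sum_j(-1)^j(\chi^\infty\psi)(\cdot+2jL)$ on $[-L,L]$, and $\chi^\infty\psi$ is a Schwartz function.

For fixed $\phi\in C_c^\infty$, the Riemann sums \eqref{riemann} converge. Together with strong convergence, this gives $[\phi\Pi,\chi]\to[\phi\Pi,\chi^\infty]$ in Hilbert--Schmidt norm. We have $md\to d_0>0$, so $w^d-e^{-d_0\cosh\xi}\to0$ in $H^1[-L,L]$. By \eqref{comm} and approximation, $[r^d\Pi,\chi]$ converges in Hilbert--Schmidt norm too. Hence each trace in \eqref{kappa} converges, to a limit determined by $y$ and the order.

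Two possible orders differ only among points $y_j$ on a common horizontal line. We can approximate such points by lattice points in a common row. Then \eqref{kappa} holds for both orders, so the two limits agree.
\end{proof}

Let $H^a_\eps(f)=4\eps^2\sum_xH(x)f(2\eps x)$. By Lemma \ref{cumulants}, for $f$ supported in a fixed compact set,
\begin{equation}\label{LN}
\|H_\eps^a(f)\|_{L^N(\P_a)}\le C_N\|f\|_\infty .
\end{equation}
In particular, uniformly small errors in test functions can be ignored.

\begin{proposition}\label{smeared}
Both $\sqrt\pi H^a_\eps$ and $\sqrt\pi H_\eps$ converge to $\varphi$ in finite-dimensional distributions and with all moments, and $H_\eps(f)-H_\eps^a(f)\to0$ in every $L^N$.
\end{proposition}
\begin{proof}
By Lemma \ref{cumulants} and dominated convergence, the joint cumulant of the $H_\eps^a(f_j)$ tends to $\int\kappa_N(\mu y)\prod_jf_j(y_j)\,dy$. When all $f_j=f$, this is at most $C_f^NN!$ in modulus, so the limiting moments determine a law.

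The off-diagonal blocks of $\chi^\infty$ have kernel $1/(4\pi\cosh\frac{\xi-\xi'}2)$. Thus, with $K_0$ the modified Bessel function,
\[
\kappa_2(y)=\frac1{16\pi^2}\iint\frac{g_{12}^\infty(\xi)g_{12}^\infty(\xi')}{\cosh^2\frac{\xi-\xi'}2}\,d\xi\,d\xi'=\frac1{4\pi^2}\int_\R\frac{K_0(2|y_1-y_2|\cosh v)}{\cosh^2v}\,dv .
\]
The Fourier transform of $\pi\kappa_2$ is
\[
\frac12\int_\R\frac{dv}{\cosh^2v\,(|k|^2+4\cosh^2v)}=\int_0^1\frac{(1-b^2)\,db}{4+|k|^2(1-b^2)}=\mathsf C(|k|)\le\frac16 .
\]
So the covariances agree with Theorem \ref{BWthm}(a).

Next, \eqref{Tdef} gives $T(e^{2i\eps k})=1+2\eps(\mu\beta_1+k\beta_0)+O(\eps^2)$ for fixed $k$, where
\[
\beta_1=\frac1{\sqrt2}\begin{pmatrix}-1&1\\1&1\end{pmatrix},\qquad\beta_0=\begin{pmatrix}0&i\\-i&0\end{pmatrix}.
\]
Also $r(e^{ik})\le e^{-c|k|}$ for $|k|\le\pi$. Apply dominated convergence to the Fourier integral for the kernel of Lemma \ref{particles}. At cell displacement $y/2\eps$, this kernel divided by $2\eps$ converges, locally uniformly off the horizontal axis, to the fundamental solution of $\partial_1+\mu\beta_1+i\beta_0\partial_0$. That solution is $S\gamma^1$, for $\gamma^1=\beta_1$ and $\gamma^0=i\beta_1\beta_0$. Summation by parts in \eqref{grad} and the cumulant formula for determinantal processes now give
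\begin{equation}\label{match}
\int\kappa_N(\mu y)\prod_j\partial_0f_j(y_j)\,dy=\int\mathcal F_N(y)\prod_jf_j(y_j)\,dy,
\end{equation}
provided the supports of the $f_j$ have disjoint projections to the vertical axis.

For $N\ge3$ both kernels are locally integrable, and multiplying $f_j$ by a function of the vertical coordinate commutes with $\partial_0$. So for arbitrary $f_j$, the integrals over the horizontal coordinates agree for almost all vertical coordinates. Hence \eqref{match} holds without the support condition. By Theorem \ref{BWthm}(b), $\sqrt\pi H^a_\eps(\partial_0f)\to\varphi(\partial_0f)$ in law. The functions $\partial_0f$ are dense in $L^2(\R^2)$ and $\mathsf C$ is bounded, so this extends to all test functions. Joint convergence follows by linearity, and convergence of moments from \eqref{LN}.

Finally, the height of any face differs from that of a neighbouring $a$-face by at most two terms $\pm(\ind_{e\text{ is a dimer}}-\frac14)$. Up to an error controlled by \eqref{LN}, $H_\eps(f)-H_\eps^a(f)$ is a bounded weighted average of such terms. By \eqref{KK}, the symbol of $K^{-1}$ is dominated by an integrable function as $a\to1$. Thus the entries of $K^{-1}$ converge uniformly to those at $a=1$, which vanish at infinity. Edge probabilities therefore tend to $\frac14$, and covariances at macroscopic distance tend to $0$. So the average tends to $0$ in $L^2$, and hence in every $L^N$.
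\end{proof}

\subsection{Spreading out the charges}
To compare pointwise and mollified exponentials, we replace each point $x_j$ by a finitely supported probability measure $\rho_j$ on $\Z^2$. Put $H(\rho_j)=\sum_x\rho_j(x)H(x)$, and define $\cR_a(\rho;\alpha)$ accordingly for $\alpha$ near $0$.

\begin{proposition}\label{cluster}
Let $b_1<\dots<b_{n+1}$ and $d\ge1$ be integers, and let $\rho_j$ be supported in the rows $b_j+d\le t\le b_{j+1}-d$. Then $\cR_a(\rho;\cdot)$ extends holomorphically to the polydisc $\{\max_j|\alpha_j|<\frac12\}$, with the following bounds.

\textup{(a)} If all $|\alpha_j|\le\beta<\frac12$, then $|\cR_a(\rho;\alpha)|\le e^{C\Lambda(d)}$, with $C=C(n,\beta)$.

\textup{(b)} Let $n=2$ and $\alpha_1=-\alpha_2\in(-\frac12,\frac12)$. If each support has diameter at most $d$ and lies within distance $4d$ of the row $b_2$, then $|\cR_a(\rho;\alpha)|\le C(1+(md)^{-1/2})$, with $C=C(\alpha_1)$.
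\end{proposition}
\begin{proof}
Let $U_j$ be the product of the operators $g_xe^{2\pi i\alpha_j\rho_j(x)\chi}g_x^{-1}$, ordered by rows, and let $\tilde U_j=T^{-b_j}U_jT^{b_{j+1}}$. Then $\tilde U_j$ is a product of factors $T$ and factors $e^{cB}$, where $B=2\pi i\alpha_ju^s\chi u^{-s}$ and the numbers $c\ge0$ add up to $1$. It begins and ends with $T^d$. To an operator $U$ associate
\[
Y=U_{PP}^{-1},\qquad A=U_{QP}Y,\qquad A'=YU_{PQ},\qquad X=U_{QQ}-U_{QP}YU_{PQ}.
\]

\emph{Bounds on the blocks.} Build $\tilde U_j$ from the identity by multiplying on the left. A factor $T$ sends $(A,Y)$ to $(rAr,Yr)$. Along the flow $\dot U=BU$,
\begin{equation}\label{riccati}
\dot A=(Q-A)B(P+A),\qquad\dot Y=-YPB(P+A).
\end{equation}
Since $(Q-A)(P+A)=0$, we may replace $\chi$ by $\chi-\frac12$ in the first equation. This gives $\|\dot A\|\le\pi\beta(1+\|A\|^2)$. Hence $\|A\|\le\tan\pi\beta$ throughout. Gronwall's inequality then bounds $\|Y\|$, so $U_{PP}$ stays invertible.

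Put $\Phi=r^dQ$ and take the commutator of the first equation in \eqref{riccati} with $\Phi$. By \eqref{Lambda},
\[
\|[\Phi,\dot A]\|_2\le C\|[\Phi,A]\|_2+C\Lambda(d)^{1/2}.
\]
Factors $T$ do not increase $\|[\Phi,A]\|_2=\|r^dA\|_2$. After the final factor $T^d$ we therefore have $\|A\|_2^2\le C\Lambda(d)$. The same argument applies to $\tilde U_j^{-1}$ with $P$ and $Q$ exchanged. As $X=((U^{-1})_{QQ})^{-1}$ and $A'=-(U^{-1})_{PQ}X$, the blocks of $\tilde U_j$ satisfy
\begin{equation}\label{blocks}
\|X_j\|+\|Y_j\|\le C,\qquad\|A_j\|_2^2+\|A_j'\|_2^2\le C\Lambda(d).
\end{equation}

\emph{Proof of (a).} The $QQ$, $QP$, $PQ$ and $PP$ blocks of $\cT(U)$ are $X-1$, $A$, $A'$ and $1-Y$. The $QQ$ and $PP$ blocks of $1+\cT G$ are unipotent, and eliminating them gives $\det(1+\cT G)=\det(1+\mathsf M\mathsf M')$, where
\[
\mathsf M_{jk}=\ind_{j<k}A_j'X_{j+1}\cdots X_{k-1},\qquad\mathsf M'_{kj}=\ind_{j<k}A_kY_{k-1}\cdots Y_{j+1}.
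\]
Using the blocks of $\tilde U_j$ instead of those of $U_j$ only conjugates $\mathsf M\mathsf M'$ by $\operatorname{diag}(T^{b_{j+1}})$. Apply this with $\omega_R$ in place of $\chi$, use \eqref{algebra} and \eqref{finiteR}, and let $R\to\infty$. We get $\cR_a(\rho;\alpha)=\det(1+\mathsf M\mathsf M')$ near $\alpha=0$. By \eqref{blocks}, the right side is holomorphic on the polydisc and is at most $\exp(\|\mathsf M\|_2\|\mathsf M'\|_2)$ in modulus.

\emph{Proof of (b).} The Cauchy--Schwarz inequality on exterior powers gives
\[
|\cR_a|^2=|\det(1+A_1'A_2)|^2\le\det(1+A_1'A_1'^*)\det(1+A_2A_2^*).
\]
Put $\ell=\log_+(1/md)$. We show that $\log\det(1+AA^*)\le\ell/2+C$ for $A=A_2$; the other factor is treated in the same way. After a horizontal translation, the support lies in $|s|\le d$. Write $\alpha=\alpha_2$, let $A_0=(\cT_\alpha)_{QP}$, and let $E$ be multiplication by $\ind_{|\xi|\le\ell}$. By \eqref{chihat}, $A_0$ is the Fourier multiplier $(\lambda-1)/(e^{\pi k}+\lambda e^{-\pi k})$, where $\lambda=e^{2\pi i\alpha}$.

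Iterating \eqref{riccati} expresses the $N$th Taylor coefficient of $A$ in $\alpha$ as a combination, of total weight at most $C_N$, of words
\[
r^d\,\phi_0Q\,\chi\,\phi_1\Pi_1\,\chi\cdots\chi\,\phi_NP .
\]
Here $\Pi_i\in\{P,Q\}$ and $\phi_i=u(\xi)^sw(\xi)^t$ with $|s|\le2d$ and $0\le t\le4d$. Deleting $r^d$ and all $\phi_i$ gives the corresponding coefficient of $A_0$.

By Lemma \ref{uw}, the norms $\|(w^d)'\|_{L^2}$, $\|w^d(\phi_i-1)\|_{H^1}$ and $\|w^d-\ind_{|\xi|\le\ell}\|_{L^2}$ are bounded. Replacing one $\phi_i$ by $1$ thus costs $O_N(1)$ in Hilbert--Schmidt norm. To see this, use \eqref{comm} to move $r^d$ next to $\phi_i-1$, and then to move $r^d(\phi_i-1)\Pi_i$ to the end of the word whose projection annihilates it. Once all $\phi_i$ are removed, the word is $r^d$ times a multiplier with exponentially decaying symbol. So replacing $r^d$ by $E$ also costs $O_N(1)$.

Thus every Taylor coefficient of $A-EA_0$ is bounded. On a circle of radius $\beta\in(|\alpha|,\frac12)$, both $\|A\|_2$ and $\|EA_0\|_2$ are $O(\sqrt{1+\ell})$. Cauchy's estimates give, for every $N$,
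\[
\|A-EA_0\|_2\le C_N+C(|\alpha|/\beta)^N\sqrt{1+\ell}.
\]
Put $B_0=A_0A_0^*$. Then $AA^*-EB_0E$ has trace norm $o(\ell)+O(1)$, and $\log\det(1+\cdot)$ is Lipschitz in trace norm on positive operators. The inequality of Laptev and Safarov \cite{LS}, applied to $\log(1+\cdot)$, states that
\[
\log\det(1+EB_0E)\le\tr\big(E\log(1+B_0)\big)+\tfrac12\|EB_0(1-E)\|_2^2 .
\]
The symbol of $B_0$ is the Schwartz function $b(k)=\sin^2\pi\alpha/(\cosh^2\pi k-\sin^2\pi\alpha)$, so the last term is bounded. The trace is $\frac\ell L\sum_k\log(1+b(k))$, and
\[
\frac1L\sum_k\log(1+b(k))\to\frac1\pi\int_\R\log(1+b(k))\,dk<\frac1\pi\int_\R\log\coth^2\pi k\,dk=\frac12 .
\]
The strict inequality absorbs the error $o(\ell)$.
\end{proof}

\begin{corollary}\label{merge}
Let $y_1,\dots,y_n$ lie on distinct horizontal lines. If $a\to1$ and $m\cdot\operatorname{supp}\rho_j$ shrinks to $y_j$ for each $j$, then $\cR_a(\rho;\alpha)\to\tau(y;\alpha)$ whenever all $|\alpha_j|<\frac12$.
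\end{corollary}
\begin{proof}
The Taylor coefficients of $\log\cR_a(\rho;\cdot)$ are averages of cumulants $\kappa_a$ at points drawn from at least two of the supports. By Lemma \ref{cumulants}, they have the same limits as for point masses. For point masses, $\cR_a\to\tau$ near $\alpha=0$ by Theorem \ref{main}(i) and Proposition \ref{loops}(a). Now apply Vitali's theorem, using Proposition \ref{cluster}(a).
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{main}(ii)]
Take $\rho_j(x)$ proportional to $\eta_\delta(y_j-2\eps x)$. For fixed $\delta$, Proposition \ref{smeared} shows that the variables $2\pi H(\rho_j)$ converge jointly to $\sqrt{4\pi}(\eta_\delta*\varphi)(y_j)$.

First take two points at unit vertical distance, with charges $\pm\alpha$. By Theorem \ref{BWthm}(c), the limit of the numerator of $\cR_a$ is at least $c\delta^{2\alpha^2}$. By Proposition \ref{cluster}(a), $\cR_a$ is bounded. Therefore, for small $\delta$,
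\begin{equation}\label{lower}
\big|\E_{SG}\big[e^{i\sqrt{4\pi}\alpha(\eta_\delta*\varphi)(0)}\big]\big|^2\ge c\,\delta^{2\alpha^2}.
\end{equation}
So $V^\alpha_\delta$ is well defined, and $\E_{SG}[\prod_jV_\delta^{\alpha_j}(y_j)]=\lim_{\eps\to0}\cR_a(\rho;\alpha)$. If the $y_j$ lie on distinct horizontal lines, the claim follows from Corollary \ref{merge} by a diagonal argument.

This holds for every mollifier, and the law of $\varphi$ is rotation invariant. Hence $\tau(Oy;\alpha)=\tau(y;\alpha)$ for each rotation $O$ and a dense set of $y$, and so for all $y$ by continuity. A rotation reduces any configuration to the case already treated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
The limit \eqref{moments} is part of Proposition \ref{smeared}. If $\int f=0$, replacing $H$ by $h$ changes $H_\eps(f)$ by $O(\eps)H(0)$. This tends to $0$ in every $L^N$ by Proposition \ref{loops}(a).

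Fix $\alpha$ and $f$. For $\delta>0$ let $\rho_x(x')$ be proportional to $\eta_\delta(2\eps(x-x'))$, and for $\delta=0$ let $\rho_x$ be the point mass at $x$. Put
\[
W_{\eps,\delta}(x)=\frac{e^{2\pi i\alpha H(\rho_x)}}{\E_a[e^{2\pi i\alpha H(\rho_x)}]},\qquad W_{\eps,\delta}(f)=4\eps^2\sum_xW_{\eps,\delta}(x)f(2\eps x).
\]
By Proposition \ref{loops}(a), $W^\alpha_\eps(f)=(1+o(1))W_{\eps,0}(f)$. For fixed $\delta>0$, \eqref{LN} shows that $H(\rho_x)$ is Lipschitz in $L^2$ as a function of $2\eps x$. Approximating by finite Riemann sums and using Proposition \ref{smeared}, we get $W_{\eps,\delta}(f)\to\int fV_\delta^\alpha$ in law. This holds jointly with $\sqrt\pi H_\eps\to\varphi$, and jointly for finitely many $\alpha$ and $f$. It now suffices to prove
\begin{equation}\label{L2}
\lim_{\delta\to0}\limsup_{\eps\to0}\E_a|W_{\eps,0}(f)-W_{\eps,\delta}(f)|^2=0 .
\end{equation}
Indeed, $\int fV^\alpha_\delta$ is then Cauchy in $L^2$ by Fatou's lemma, and the limits in $\eps$ and $\delta$ can be exchanged.

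For small $\delta\ge0$, $\eps\le\eps_0(\delta)$ and $2\eps x,2\eps x'\in\operatorname{supp}f$,
\begin{equation}\label{neardiag}
\big|\E_a[W_{\eps,\delta}(x)\overline{W_{\eps,\delta}(x')}]\big|\le C(\eps|t-t'|+\delta+\eps)^{-1/2}.
\end{equation}
If $\eps|t-t'|$ exceeds a large multiple of $\delta+\eps$, this is Proposition \ref{cluster}(b). Otherwise bound the exponentials by $1$, and bound the denominators from below by \eqref{lower} or Proposition \ref{loops}(a), noting that $2\alpha^2<\frac12$.

Cut $f$ into its restrictions $f_i$ to horizontal strips of width $\varrho$, and put $D_i=W_{\eps,0}(f_i)-W_{\eps,\delta}(f_i)$. Then
\[
\E_a\Big|\sum_iD_i\Big|^2\le3\sum_i\E_a|D_i|^2+\sum_{|i-j|\ge2}\big|\E_a[D_i\overline{D_j}]\big|.
\]
By \eqref{neardiag}, the first sum is $O(\varrho^{1/2})$ for small $\eps$. In the second sum, each pair of points contributes four correlations with signs $+,-,-,+$. By Corollary \ref{merge} and compactness, they have the same limit, uniformly in the pair, as $\eps\to0$ and then $\delta\to0$. Letting $\varrho\to0$ proves \eqref{L2}.
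\end{proof}

\section{Asymptotics of $\cR_a$}\label{sec:asymp}
\subsection{An exact expression for $\cR_a$}\label{sec:exact}
\begin{proof}[Proof of Theorem \ref{diag}]
We use Lemma \ref{curve} of the appendix. On $\Gamma=\Gamma_0\cup\Gamma_1$, the number $w(\theta)$ is an eigenvalue of $T(u(\theta))$: the smaller one on $\Gamma_0$ and the larger one on $\Gamma_1$. The equation of the curve can be written $(1-au)(1-a/u)=(w-a)(a-1/w)$. So a left eigenvector is $(1,\zeta)$, where on $\Gamma$
\[
\zeta=\frac{w-a}{1-au},\qquad\bar\zeta=\frac{1-au}{a-1/w},\qquad1+|\zeta|^2=\frac{w-1/w}{a-1/w}.
\]
In particular, $a-1/w$ is negative on $\Gamma_0$ and positive on $\Gamma_1$.

Put $\Omega=(1-a^2F_-^2)^{1/2}/F_+$. Since $F_-=\overline{F_+}$ on $\Gamma$, we have there
\[
|\Omega|^4=\frac{1-a^2w(u+1/u)+a^4w^2}{w^2}=(1+a^2)(a-1/w)^2 .
\]
Hence $|\Omega|^2(1+|\zeta|^2)$ is a constant multiple of $|w-1/w|$, and so of $|u'|$. It follows that
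\[
(\mathcal W\psi)(\theta)=\Omega(\theta)\big(\psi_1(u(\theta))+\zeta(\theta)\psi_2(u(\theta))\big)
\]
is a constant multiple of a unitary map. It transforms $P$, $Q$, $T$ and the shift as claimed.

On the strip $0\le\im\theta\le\pi$, the functions $F_-$, $1/F_+$ and $(1-a^2F_-^2)^{\pm1/2}$ are holomorphic, and $|u|\le1$. Therefore $\Omega$, $\Omega\zeta$, $u/\Omega$ and $u/(\Omega w)$ are holomorphic there, and they change sign under $\theta\mapsto\theta+2L$.

Let $\psi=u^s(c_1,c_2)^{\mathsf T}$. If $s\ge0$, then $\mathcal W\psi$ is holomorphic and antiperiodic on the closed strip, so it lies in the closed span of the $e_\nu$. If $s<0$, then on $\Gamma$
\[
\overline{\mathcal W\psi}=\pm\sqrt{1+a^2}\,\frac{u^{|s|}}\Omega\big((a-1/w)\bar c_1+(1-au)\bar c_2\big),
\]
with opposite signs on $\Gamma_0$ and $\Gamma_1$. By Cauchy's theorem, $\mathcal W\psi$ is orthogonal to every $e_\nu$.
\end{proof}

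Define
\begin{gather*}
\sigma(v)=\sinh\frac v2\prod_{j\ge1}\frac{(1-p^{2j}e^v)(1-p^{2j}e^{-v})}{(1-p^{2j})^2},\\
\mathsf S_\alpha(v)=\frac{i(e^{2\pi i\alpha}-1)}{4\pi Z(\alpha)\sigma(v)}\sum_{k\in\Z}p^{(\alpha+k)^2}e^{-(\alpha+k)v}.
\end{gather*}
Let $\mathsf K_a$ be the kernel \eqref{kernel} with $g_{jk}$ and $\mathsf S_{\alpha_k}$ in place of $g_{jk}^\infty$ and $\mathsf s_{\alpha_k}$, set to zero unless $|\re\xi|,|\re\xi'|\le L$. Here $0<\vartheta\le\pi/8$.

\begin{proposition}\label{exact}
For every $a\in(0,1)$, every admissible list, and all $\alpha\in\C^n$ with $\prod_jZ(\alpha_j)\ne0$, we have $\cR_a(x;\alpha)=\det(1+\mathsf K_a)$.
\end{proposition}
\begin{proof}
By analytic continuation we may take $\alpha$ small. With $\lambda=e^{2\pi i\alpha}$ we have $\cT_\alpha=(\lambda-1)(1+(\lambda-1)\chi P)^{-1}\chi$. The $e_\nu$ are orthogonal, with $\|e_\nu\|^2=2L(1+q^{2\nu})$ and $\chi Pe_\nu=q^{2\nu}(1+q^{2\nu})^{-1}e_\nu$. So $\cT_\alpha$ has kernel
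\[
\frac{\lambda-1}{2L}\sum_\nu\frac{e^{i\pi\nu(\theta-\bar\theta')/L}}{1+\lambda q^{2\nu}},
\]
in the sense that the partial sums converge regularly. Between $\hat G_{jk}$ and $\hat G_{kl}$, the difference $\theta-\bar\theta'$ is the argument appearing in \eqref{kernel}.

Insert the partial sums into a trace in \eqref{loopsum}. The integrand is $2L$-periodic in each variable $\xi$ and holomorphic for $|\im\xi|<\pi/4$. We may therefore move the variable attached to $\hat G_{jk}$ to $\im\xi=\vartheta/(j+k)$. All arguments now have imaginary part in $(0,2\pi)$. There the partial sums converge locally uniformly to $\mathsf S_\alpha$, by Lemma \ref{szego}. Thus \eqref{loopsum} becomes $\sum_N(-1)^{N-1}N^{-1}\tr\mathsf K_a^N=\log\det(1+\mathsf K_a)$.
\end{proof}

\subsection{Asymptotic analysis}
The function $Z$ has zeros on the lines $\re\alpha=\pm\frac12$. We estimate $\mathsf K_a$ on a contour that avoids them and then use the maximum principle.

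\begin{proof}[Proof of Theorem \ref{main}(i)]
By compactness it suffices to treat $y=mx$ in a small neighbourhood of a fixed configuration $y^0$. Label the points as prescribed for $y^0$. The list $x$ is then admissible. For the moment, let $\mathsf K$ and $\tau$ be defined by \eqref{kernel} with this labelling and a fixed $\vartheta$ throughout the neighbourhood.

\emph{The factors $g_{jk}$.} Let $j<k$, $x_k-x_j=(s,t)$, and $\xi\in\ell_{jk}$ with $|\re\xi|\le L$. If $y_k^0$ lies strictly above $y_j^0$, Lemma \ref{uw} gives
\[
-\log|g_{jk}(\xi)|\ge(ct-C\vartheta|s|)\,p\cosh\re\xi .
\]
If they are level, the same holds with $c\vartheta s-C|t|$ in the bracket. Choose first $\vartheta$ and then the neighbourhood small. Then both $|g_{jk}|$ and $|g^\infty_{jk}|$ are at most $e^{-c\cosh\re\xi}$. Since $|s|+|t|=O(1/p)$, Lemma \ref{uw} also gives
\begin{equation}\label{gerr}
|g_{jk}(\xi)-g_{jk}^\infty(\xi)|\le Cp^2e^{3|\re\xi|-c\cosh\re\xi}.
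\end{equation}

\emph{The factors $\mathsf S_\alpha$.} Choose $M_L\in[M,M+1]\cap\frac\pi L\Z$. Let $\mathcal D$ be the rectangle $|\re\alpha|\le\frac12+\frac1L$, $|\im\alpha|\le M_L$. On $\mathcal D$,
\[
p^{-\alpha^2}Z(\alpha)=1+p^{1+2\alpha}+p^{1-2\alpha}+O(p^2).
\]
On the horizontal sides both powers of $p$ are positive. On each vertical side one of them has modulus $e^2$ and the other is $O(p^2)$. So $|p^{-\alpha^2}Z(\alpha)|$ is bounded above and below on $\partial\mathcal D$. There the numbers $b^k=p^{(\alpha+k)^2}/Z(\alpha)$, $k\in\{0,\pm1\}$, are bounded, and
\[
b^+b^-=O(p^2),\qquad b^0=1-b^+-b^-+O(p^2).
\]

Let $|\re v|\le2L$, with $\im v$ in a compact subset of $(0,2\pi)$. Then $\sinh(v/2)/\sigma(v)=1+O(p^2e^{|\re v|})$. For $|k|\ge2$,
\[
|p^{k^2+2k\alpha}e^{-kv}|\le e^{2|k|}p^{k^2-3|k|+4}e^{2|\re v|},
\]
and these terms sum to $O(p^2e^{2|\re v|})$. Hence, for $\alpha\in\partial\mathcal D$,
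\begin{equation}\label{Serr}
\mathsf S_\alpha=\mathsf s_\alpha+b^+(\mathsf s_{\alpha+1}-\mathsf s_\alpha)+b^-(\mathsf s_{\alpha-1}-\mathsf s_\alpha)+O(p^2e^{C|\re v|}).
\end{equation}

\emph{The determinant.} Let all $\alpha_j\in\partial\mathcal D$. Let $\tilde{\mathsf K}$ be \eqref{kernel} with each $\mathsf s_{\alpha_k}$ replaced by the main part of \eqref{Serr}. Both $\mathsf K_a$ and $\tilde{\mathsf K}$ are bounded by $Ce^{C|\re\xi|+C|\re\xi'|-c\cosh\re\xi}$. By \eqref{gerr} and \eqref{Serr}, their difference is bounded by $p^2$ times such a function. This includes the cutoff at $\pm L$, because $p^2e^{2|\re\xi|}\ge1$ beyond it. Conjugating by $e^{C|\re\xi|}$ and applying Hadamard's inequality to the Fredholm series, we obtain
\[
\det(1+\mathsf K_a)=\det(1+\tilde{\mathsf K})+O(p^2).
\]
Now
\[
\mathsf s_{\alpha\pm1}(v)-\mathsf s_\alpha(v)=\mp\frac{i(e^{2\pi i\alpha}-1)}{2\pi}e^{-(\alpha\pm1/2)v}.
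\]
For each $k$ and each sign, this contributes to \eqref{kernel} a function of $(j,\xi)$ times a function of $(l,\xi')$, which is a kernel of rank one. So $\det(1+\tilde{\mathsf K})$ is affine in each of the $2n$ numbers $b_j^\pm$, with bounded coefficients. Monomials containing some $b_j^+b_j^-$ are $O(p^2)$. The remaining polynomial is determined by its values when each pair $(b_j^+,b_j^-)$ is $(0,0)$, $(1,0)$ or $(0,1)$, and these values are the numbers $\tau(y;\alpha+k)$. By Proposition \ref{exact},
\[
\cR_a(x;\alpha)=\sum_{k\in\{-1,0,1\}^n}\tau(y;\alpha+k)\prod_jb_j^{k_j}+O(p^2).
\]

Multiply by $\prod_jZ(\alpha_j)/Z(0)$ and use $Z(0)=1+2p+O(p^4)$. This proves \eqref{expansion} on $(\partial\mathcal D)^n$. The error term multiplied by $p^{-\sum_j\alpha_j^2}$ is entire. The maximum principle, applied in each variable, extends the bound to $\mathcal D^n$.

Finally, the function we have called $\tau$ is continuous near $y^0$. For small $\alpha$ it is the limit of $\cR_a$, which does not depend on the labelling. By analyticity in $\alpha$, it agrees with Definition \ref{taudef} on the whole neighbourhood. This also proves that $\tau$ is continuous.
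\end{proof}

\appendix
\section{Identities and estimates for elliptic functions}
From \eqref{Fdef} and \eqref{pdef}, $F$ is even and real on $\R$, and
\[
F(\theta+2L)=-F(\theta),\qquad F(\theta+i\pi)=1/F(\theta),\qquad F(0)=a,\qquad F(i\pi/2)=1 .
\]
These relations give $F(L+i\pi/2)^2=-1$. Modulo $2L$ and $2\pi i$, the only zero of $F$ is $L$ and the only pole is $L+i\pi$; both are simple. Also $|F|<1$ for $|\im\theta|<\pi/2$.

\begin{lemma}\label{curve}
We have $u+1/u+w+1/w=2(a+1/a)$, and $u'/u$ is a nonzero constant multiple of $w-1/w$. Modulo $2L$, the function $u$ maps the strip $0<\im\theta<\pi$ into the unit disc and maps each of $\Gamma_0,\Gamma_1$ bijectively onto the unit circle. We have $0<w<1$ on $\Gamma_0$ and $w>1$ on $\Gamma_1$. On $|\im\theta|<\pi$, the function $1-a^2F^2$ has a nonvanishing $2L$-periodic holomorphic square root.
\end{lemma}
\begin{proof}
The sum equals $(F_++1/F_+)(F_-+1/F_-)$. The poles of each factor are zeros of the other, so this elliptic function is constant. Its value at $\theta=i\pi/4$ is $2(a+1/a)$.

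The functions $u'/u$ and $w-1/w$ have the same four simple poles. Both are odd under $\theta\mapsto i\pi-\theta$, so both vanish at the four fixed points of this involution. Their ratio is therefore constant.

On $\Gamma_0\cup\Gamma_1$ we have $F_-=\overline{F_+}$. Thus $|u|=1$ and $w=|F_+|^2$, which gives the inequalities for $w$. In the strip, $u$ has no poles and has the two zeros $L+i\pi/4$ and $L+3i\pi/4$. It is thus a proper map of degree two onto the disc, of degree one on each boundary circle.

Finally, $1-a^2F^2$ is elliptic of order two, with a double pole at $L+i\pi$ and a double zero at $i\pi$, and it is positive on $\R$.
\end{proof}

\begin{lemma}\label{uw}
Uniformly for small $p$, $|\re\xi|\le L$ and $0\le\im\xi\le\pi/8$,
\[
\log w=-m\cosh\xi+O(p^3e^{3|\re\xi|}),\qquad\log u=im\sinh\xi+O(p^3e^{3|\re\xi|}),
\]
and these expansions may be differentiated once. Moreover,
\[
-\log|w|\asymp p\cosh\re\xi,\qquad-\log|u|\asymp(\im\xi)\,p\cosh\re\xi .
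\]
\end{lemma}
\begin{proof}
Each $F_\pm$ is a product of factors $(1-\zeta)/(1+\zeta)$ with $|\zeta|\le1$ and $|\arg\zeta|=\pi/4\pm\im\xi\in[\pi/8,3\pi/8]$. The moduli $|\zeta|$ are the same for both signs, and their sum is comparable to $p\cosh\re\xi$. In this region $\log\frac{1-\zeta}{1+\zeta}=-2\zeta+O(|\zeta|^3)$, also after applying $\zeta\partial_\zeta$. Hence
\[
\log F_\pm=-4p\cosh(\xi\pm i\pi/4)+O(p^3e^{3|\re\xi|}),
\]
which gives the expansions. Furthermore,
\[
-\log\Big|\frac{1-\zeta}{1+\zeta}\Big|=\operatorname{artanh}\frac{2|\zeta|\cos\arg\zeta}{1+|\zeta|^2}.
\]
Both this quantity and minus its derivative in $|\arg\zeta|$ are comparable to $|\zeta|$. Summing over the factors gives the last two claims.
\end{proof}

\begin{lemma}\label{szego}
For $\alpha$ near $0$, $\lambda=e^{2\pi i\alpha}$ and $0<\im v<2\pi$,
\[
\mathsf S_\alpha(v)=\frac{\lambda-1}{2L}\sum_{\nu\in\Z+1/2}\frac{e^{i\pi\nu v/L}}{1+\lambda q^{2\nu}} .
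\]
\end{lemma}
\begin{proof}
This is a form of Kronecker's classical identity. Under $v\mapsto v+2L$, the series defining $\mathsf S_\alpha$ is multiplied by $e^v/p$, and $\sigma$ by $-e^v/p$. So $\mathsf S_\alpha$ is antiperiodic. Also $\mathsf S_\alpha(v-2\pi i)=-\lambda\mathsf S_\alpha(v)$. In the rectangle with corners $\pm L\pm i\pi$, the only pole is $v=0$, with residue $i(\lambda-1)/2\pi$. Let $c_\nu$ be the integral of $\mathsf S_\alpha(v)e^{-i\pi\nu v/L}$ along the top side, from left to right. The residue theorem gives $(1+\lambda q^{2\nu})c_\nu=\lambda-1$, and the claim is the Fourier expansion of $\mathsf S_\alpha$.
\end{proof}

\end{document}
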